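\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\T{\mathcal T}
\def\hT{\widehat{\mathcal T}}
\def\Q{\mathcal Q}
\def\N{\mathcal N}
\def\H{\mathcal H}
\def\Y{\mathcal Y}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\BB{\mathbb B}
\def\bx{\mathbf x}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}

\begin{document}
\title{Convex hulls of finite sets in Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all but finitely many surfaces $S$ of finite type, we find a finite subset of the Teichm\"uller space $\T(S)$ whose convex hull for the Teichm\"uller metric is the whole of $\T(S)$. In particular the hull of a compact set need not be compact, which answers a form of a question of Masur. We deduce that every geodesically convex function on $\T(S)$ is constant. The proof uses geodesics whose short curves all lie in expanding annuli, and follows each thick piece at its own scale.
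\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $n$ punctures and negative Euler characteristic. Two points of $\T(S)$ are joined by exactly one geodesic segment for the Teichm\"uller metric. Call a set \emph{convex} if it contains the segment joining any two of its points, and write $\hull(F)$ for the smallest convex set containing $F$. Masur \cite{M09} asked whether the hull of three points can be all of $\T(S)$. As far as we know, it has remained open even whether the hull of a finite set, or of a compact set, must be bounded; see the discussion in \cite{Toy}. We prove:

\begin{introthm}[Theorem~\ref{main}]\label{A}
There is a number $N$ such that, whenever $g+n\ge N$, some finite set $F\subset\T(S)$ satisfies $\hull(F)=\T(S)$.
\end{introthm}

No closure is taken here. The theorem settles the question of boundedness, but it falls short of Masur's original formulation: our set $F$ is large, and we do not show that three points suffice. We also say nothing about the finitely many remaining surfaces.

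\begin{introcor}[Section~\ref{sec:hulls}]\label{B}
If $g+n\ge N$, every sufficiently large ball about a given point has hull $\T(S)$, and every real function on $\T(S)$ that is convex along Teichm\"uller geodesics is constant.
\end{introcor}

Our setting resembles that of the comparison of lines of minima with Teichm\"uller geodesics by Choi, Rafi and Series \cite{CRS}. Building on \cite{Mi,R}, they control a path in the thin part by treating each thick piece at its own flat scale, and each short curve $\alpha$ through the annulus around it. Along a Teichm\"uller geodesic they obtain
$$1/l(\alpha)\asymp\max\{D_t(\alpha),\log K_t(\alpha)\}.$$
The first term comes from a flat cylinder. The second comes from an expanding annulus, $K_t(\alpha)$ being the ratio of the flat size of an adjacent thick piece to the flat length of $\alpha$. We work where the second term governs every short curve. There the estimate sharpens to an asymptotic identity: the pieces evolve independently, and the plumbing parameter of a short curve is the ratio of the leading coefficients of the differentials on its two sides.

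\medskip

The proof then has three steps. In the regime just described, one piece carries almost all the area and moves at unit speed. We first show that each of the other pieces can be held still, or made to run along a small circular arc bending in any direction we choose. Such arcs leave every round ball.

Next we take a large number of pieces and confine them to a ball for an $\ell^r$ norm. At any point of its boundary we let one piece move fast and bend many others. The total gain exceeds the cost, so both ends of the geodesic lie inside the ball. The hull of the ball therefore contains a larger ball. We call this configuration an \emph{engine}. Because the growth can be repeated without using anything up, an engine can drive the rest of the surface to any conformal structure.

Finally we place two disjoint engines on $S$. Used in turn, they carry one open set to all its translates under the mapping class group. Ergodicity of the geodesic flow finishes the proof.

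\medskip

It has been known since Masur's work \cite{M75} that the Teichm\"uller metric is not negatively curved. Lenzhen and Rafi \cite{LR} proved that balls are quasi-convex, which controls any fixed number of steps in the construction of a hull. The closest earlier result is that of Fortier Bourque and Rafi \cite{FR}, who found non-convex balls. The idea of detecting non-convexity by letting geodesics degenerate to flat surfaces of infinite area is theirs. In the other direction, hulls of compact sets are compact in two Teichm\"uller spaces of real dimension two \cite{Toy}. Among our tools, towers are a special case of the twisted differentials of \cite{BCGGM}, and frozen differentials are the half-plane differentials studied by Gupta and Wolf \cite{GW}.

\medskip

Section~\ref{sec:prelim} collects background. Section~\ref{sec:towers} describes the limiting geodesics. Sections~\ref{sec:one} and~\ref{sec:many} carry out the first two steps above, and Section~\ref{sec:hulls} proves Theorem~\ref{A}. Two auxiliary proofs are postponed to the Appendix.

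\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We treat punctures as marked points. Each Teichm\"uller space is regarded as a bounded domain by a Bers embedding, and $|\cdot|$ is the Euclidean norm.

For $\zeta$ in the upper half-plane put $A_\zeta(x+iy)=x+\zeta y$. Composing the natural charts of a quadratic differential $q$ with $A_\zeta$ gives a differential $A_\zeta q$ on a new marked Riemann surface. The Beltrami coefficient of this deformation is
\begin{equation}\label{beltrami}
\frac{1+i\zeta}{1-i\zeta}\,\frac{\bar q}{|q|}.
\end{equation}
We apply this to differentials with simple and triple poles. It preserves the orders of zeros and poles, and $A_\zeta q$ is continuous in $(\zeta,q)$. For $0<s<\pi/2$ we write
$$\zeta_\pm=\pm\sin s+i\cos s .$$

\subsection{Teichm\"uller geodesics}
If $q\neq0$ is integrable, the surfaces underlying $A_\zeta q$ form a Teichm\"uller disc. The unit semicircle is a hyperbolic geodesic, so the surface at $\zeta=i$ lies on the segment joining the surfaces at $\zeta_-$ and $\zeta_+$.

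By the theorem of Masur and Veech \cite{M82,V}, the geodesic flow over moduli space is ergodic for a finite measure of full support. We also need the following, proved in the Appendix.

\begin{lemma}\label{finite}
Every compact subset of $\T(S)$ lies in the hull of a finite set.
\end{lemma}

\subsection{Plumbing coordinates}
Let $\sigma$ be a multicurve consisting of separating curves. Pinching $\sigma$ divides $S$ into \emph{pieces} $v$, which are joined at \emph{nodes} in the pattern of a tree. At each node of each piece choose a local coordinate depending holomorphically on the point of $\T(v)$. This is possible because $\T(v)$ is contractible and Stein. Put
$$\N_\sigma=\prod_v\T(v)\times\CC^\sigma .$$
Let $x=(X,\tau)\in\N_\sigma$ have all $\im\tau_e$ large. For each $e\in\sigma$, identify the two coordinates $z,w$ at the node by $zw=e^{2\pi i\tau_e}$. With markings fixed by continuity, this gives a point $\Pi(x)\in\T(S)$.

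For $h\in\RR^\sigma$ write $x+ih=(X,\tau+ih)$. Saying that $h$ is large, or that $h\ge h_0$, refers to all its entries. If $A\subset\N_\sigma$ is compact and $h$ is large, then $\Pi$ is defined and locally biholomorphic near $A+ih$.

We use the following standard description of a change of coordinates; see \cite[Chapter XI]{ACG} and \cite{HK}.

\smallskip
\noindent(P) \emph{Let $z'=c_ez+O(z^2)$ and $w'=c'_ew+O(w^2)$ be other coordinates at the nodes, depending holomorphically on $X$ and possibly on further parameters. Plumbing by $z'w'=e^{2\pi i\tau'_e}$ gives the surface
$$\Pi\big(X+o(1),\,\tau+o(1)\big),\qquad \tau_e=\tau_e'-\tfrac1{2\pi i}\log(c_ec_e'),$$
as all $\im\tau'_e\to\infty$. The errors are continuous, and they are uniform on compact sets of parameters.}
\smallskip

Indeed, the new family of stable curves is pulled back holomorphically from the old one. The two smoothing parameters of a node differ by a nonvanishing holomorphic factor, whose value on the pinched surface is determined by the tangent vectors of the coordinates.

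\subsection{Differentials with a triple pole}\label{sec:triple}
Let $W$ be a piece with a distinguished node $p$ and coordinate $w$. Let $\Q(W)$ be the space of triples $(X,q,t)$, where $X\in\T(W)$, $t\in\CC$, and $q$ is a differential on $X$ with
$$q=\big(e^{2\pi it}+O(w)\big)\,dw^2/w^3$$
at $p$, with at most simple poles at the other marked points, and with no further poles. We abbreviate the triple to $q$ and set
$$\pr(q)=(X,t)\in\hT(W):=\T(W)\times\CC .$$
We say that $q$ lies \emph{over} $\pr(q)$. By Riemann--Roch, $\pr$ is an affine bundle and $\dim_\CC\Q(W)=\dim_\RR\hT(W)$. The maps $A_\zeta$ act on $\Q(W)$, with $t$ continued along paths. They commute with adding an integer to $t$. They also commute with multiplying $q$ by a positive number, which adds an imaginary number to $t$.

The space $\Q(W)$ is stratified by the orders of $q$ at its zeros and at the marked points. We call $q$ \emph{generic} if its zeros are simple and it has a pole at every marked point. This is the open stratum, and all others have smaller dimension.

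Let $\hat X$ be the double cover on which $\sqrt q$ is defined. It is branched at $p$, so it is connected and $\sqrt q$ has no residue. The \emph{periods} of $q$ are the integrals of $\sqrt q$ over anti-invariant cycles that avoid $p$, relative to the zeros and the other marked points. They are holomorphic local coordinates on each stratum \cite{BCGGM,BS}. In these coordinates
\begin{equation}\label{periods}
A_\zeta(u+iv)=u+\zeta v\qquad(u,v\text{ real}).
\end{equation}

\section{Geodesics with expanding annuli}\label{sec:towers}

Choose one piece as \emph{root}. Each $e\in\sigma$ then has an \emph{upper} side, facing the root, and a \emph{lower} side.

\begin{definition}
A \emph{tower} over $x=(X,\tau)\in\N_\sigma$ consists of a root and a meromorphic quadratic differential $q_v$ on each piece. The only poles allowed are simple poles at punctures and the following poles at the nodes. On the upper and lower sides of $e$ the differentials are $(b_e+O(z))\,dz^2/z$ and $(a_e+O(w))\,dw^2/w^3$ respectively, where $b_e\ne0$ and
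\begin{equation}\label{match}
a_e=e^{2\pi i\tau_e}\,b_e .
\end{equation}
\end{definition}

Applying $A_\zeta$ to every $q_v$, and continuing $\tau$ by means of \eqref{match}, gives a tower over a point $x(\zeta)$. We call $x(\zeta_\pm)$ the \emph{ends} of the tower. A subset of $\N_\sigma$ is \emph{saturated} if it contains $x$ whenever, for some $s$, it contains both ends of a tower over $x$.

\begin{proposition}\label{limit}
Let $K_h\subset\T(S)$ be convex sets, defined for all large $h$. Let $\H$ be the set of points of $\N_\sigma$ having a neighbourhood $O$ such that $\Pi(O+ih)\subset K_h$ for all large $h$. Then $\H$ is open and saturated. If $A\subset\H$ is compact, then $\Pi(A+ih)\subset K_h$ for all large $h$.
\end{proposition}

\begin{proof}
Only saturation needs proof. Suppose a tower over $x$ has its ends in $\H$. On each piece the differentials with the allowed poles form a vector bundle. Working down from the root, we can therefore extend the tower to a continuous family of towers over the points $x'$ of a closed ball $O$ about $x$. Shrink $O$ so that all their ends lie in $\H$.

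At a pole of odd order, $\sqrt q$ has a primitive $\xi$, unique up to sign, that changes sign on going once around the pole. On the upper and lower sides of $e$ put, respectively,
$$z'=\xi^2/4=b_ez+O(z^2),\qquad w'=4/\xi^2=w/a_e+O(w^2).$$
Plumb by $z'w'=e^{-2\pi h_e}$. In flat coordinates this identification is
\begin{equation}\label{glue}
\xi_{\rm upper}=\pm e^{-\pi h_e}\,\xi_{\rm lower}.
\end{equation}
Multiply each $q_v$ by the product of the numbers $e^{-2\pi h_e}$ over the curves separating $v$ from the root. The rescaled differentials fit together to form a nonzero integrable differential $Q$ on $S$.

The map \eqref{glue} commutes with $A_\zeta$. Hence $A_\zeta Q$ arises in the same way from the tower $(A_\zeta q_v)$. By (P) and \eqref{match}, its underlying surface is $\Pi(x'(\zeta)+ih+o(1))$. This holds uniformly for $x'\in O$ and for $\zeta$ on the arc from $\zeta_-$ to $\zeta_+$.

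For large $h$ the surfaces at $\zeta_\pm$ thus lie in $K_h$, and so does the surface at $\zeta=i$. The latter is $\Pi(G_h(x')+ih)$, where $G_h$ is continuous and tends uniformly to the identity of $O$. By Brouwer's theorem, $G_h(O)$ contains the concentric ball of half the radius once $h$ is large. So $x\in\H$.
\end{proof}

In \eqref{glue} the two sides of $e$ differ in flat size by a factor comparable to $e^{\pi h_e}$, and the annulus between them is expanding. This is the sense in which \eqref{match} refines the term $\log K_t$ of \cite{CRS}.

\section{Motion of one thick piece}\label{sec:one}

Throughout this section $W$ is as in Section~\ref{sec:triple}. The \emph{ends} of $q\in\Q(W)$ are the points $\pr(A_{\zeta_\pm}q)$.

\subsection{Frozen differentials}
Call $q\in\Q(W)$ \emph{frozen} if all its periods are real. By \eqref{periods}, the path $A_\zeta q$ then has constant period coordinates, so $A_\zeta q=q$ for all $\zeta$. The existence statement below belongs to the theory of \cite{GW}. The Appendix contains a proof of the version we need.

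\begin{lemma}\label{exist}
There is a frozen differential over every point of $\hT(W)$. If $q_n$ are frozen and $\pr(q_n)$ converges, then a subsequence of $q_n$ converges to a frozen differential.
\end{lemma}

The frozen differentials in a stratum form a real submanifold, whose dimension is the complex dimension of the stratum.

\begin{lemma}\label{immersion}
On the frozen locus of each stratum, $\pr$ is an immersion. On the generic frozen locus it is a local diffeomorphism, and its image is open and has full measure.
\end{lemma}

\begin{proof}
A vector in the kernel is a variation $\dot q$ on a fixed marked surface, with at most a double pole at $p$. Since it is tangent to the stratum, $\dot q$ has order at least $k-1$ at an unmarked zero of order $k$. It has order at least $k$ at any other marked point where $q$ has order $k$. Hence $\dot q/(2\sqrt q)$ is a holomorphic one-form on $\hat X$. Its periods are derivatives of periods of $\sqrt q$, so they are real, and the form vanishes.

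The second statement follows from Lemma~\ref{exist} by counting dimensions.
\end{proof}

\subsection{Circular arcs}
The next lemma applies to $\Psi=\pr$, written in period coordinates near a generic frozen differential.

\begin{lemma}\label{push}
Let $\Psi$ be a holomorphic map from a neighbourhood of $u_0\in\RR^d$ in $\CC^d$ to $\CC^{d/2}$, whose restriction to $\RR^d$ is a local diffeomorphism at $u_0$. Then $\Psi(u_0)$ has a neighbourhood $O$ with the following property. For each $s$ and each sufficiently small $\delta>0$ there is $\eta>0$ such that, whenever $y\in O$ and $|y-c|\le1$, there are $u,v\in\RR^d$ with $|v|=O(\delta)$ and
$$\Psi(u+iv)=y,\qquad |\Psi(u+\zeta_\pm v)-c|\le(1-\eta)\,|y-c| .$$
\end{lemma}

\begin{proof}
Let $u(y)$ be the real solution of $\Psi(u)=y$ near $u_0$. Given a small vector $V$, let $v\in\RR^d$ solve $d\Psi_{u(y)}(v)=V$. By the inverse function theorem there is a real $u=u(y)+O(|V|)$ with $\Psi(u+iv)=y$. Since $\Psi$ is holomorphic,
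$$\Psi(u+\zeta v)=y+(\zeta-i)V+O(|V|^2)$$
for $|\zeta|=1$, uniformly for $y$ near $\Psi(u_0)$. Take $V=-i\delta(y-c)$. Then
$$\Psi(u+\zeta_\pm v)-c=\big(1-\delta(1-\cos s)\mp i\delta\sin s\big)(y-c)+O(\delta^2|y-c|^2).$$
The first factor has modulus $1-\delta(1-\cos s)+O(\delta^2)$.
\end{proof}

\subsection{Convexity for a single piece}

\begin{theorem}\label{leaf}
Let $0<s_0<\pi/2$, and let $U\subset\hT(W)$ be nonempty, open and invariant under imaginary translations of $t$. Suppose that $\pr(q)\in U$ whenever both ends of $q$, for some $s\le s_0$, lie in $U$. Then $U=\hT(W)$.
\end{theorem}

\begin{proof}
\emph{Step 1: $U$ has the form $U_0\times\CC$.} Given $(X,t)$ and a small real $\theta$, take a frozen $q$ over $(X,t-\theta/\pi)$. Then $e^{2i\theta}q$ lies over $(X,t)$. Since $q$ is frozen,
$$A_\zeta(e^{2i\theta}q)=(\cos\theta+\zeta\sin\theta)^2q .$$
Both ends have underlying surface $X$, and at both of them $\re t$ has changed by $-(1-\cos s)\theta/\pi+O(\theta^2)$. Here $\theta$ may have either sign. So no component of the open set $\{\re t:(X,t)\in U\}$ has a finite endpoint.

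\smallskip
\emph{Step 2: no generic frozen differential lies over $\partial U$.} Suppose one does. Take $c\in U$ very close to its base point. The largest open ball about $c$ contained in $U$ has a point $y\notin U$ on its boundary. Lemma~\ref{push} gives a differential over $y$ with both ends in this ball, a contradiction.

\smallskip
\emph{Step 3: reduction to a submanifold.} Cover the non-generic frozen loci by countably many open sets which $\pr$ embeds. Their images $N_1,N_2,\dots$ are submanifolds of positive codimension. By Lemma~\ref{exist} and Step 2 they cover $\partial U$.

Suppose $\partial U\ne\emptyset$. Each $N_k$ is a countable union of compact sets. By Baire's theorem there are an open set $O$ and an index $k$ with $\emptyset\ne\partial U\cap O\subset N_k$. Shrink $O$ so that it is a ball in which $N_k$ is a standard disc. Each component of $O\setminus N_k$ either lies in $U$ or misses it, and at least one lies in $U$. This leaves two cases.

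\smallskip
\emph{Case A: $O\setminus N_k\subset U$.} Pick $y=(X,t)\in\partial U\cap O$. By Step 1, $T_yN_k$ contains $0\times\CC$. So it projects to a proper real subspace of $T_X\T(W)$. This subspace is annihilated by $\mu\mapsto\re\int\psi\mu$ for some nonzero integrable differential $\psi$.

Take $q_0$ over $y$ and put $q=q_0+iL\psi$, which also lies over $y$. By \eqref{beltrami}, the underlying surface of $A_\zeta q$ moves along the semicircle with velocity $\frac i2\bar q/|q|$ at $\zeta=i$. Its pairing with $\psi$ tends to $\frac12\int|\psi|$ as $L\to\infty$. Fix $L$ large. For small $s$, the surfaces $X_\pm$ at the two ends then satisfy $(X_\pm,t)\in O\setminus N_k$. By Step 1 both ends lie in $U$. Hence $y\in U$, a contradiction.

\smallskip
\emph{Case B: $N_k$ is a hypersurface and $U\cap O=\{\phi<0\}$, where $\phi$ is a defining function for $N_k$.} For almost every $y\in N_k\cap O$, each $N_l$ through $y$ is a hypersurface tangent to $N_k$ at $y$. Fix such a point $y$, and take frozen differentials $q_n$ with $\pr(q_n)\in U$ and $\pr(q_n)\to y$. By Lemma~\ref{exist} we may assume $q_n\to q_0$, with $q_0$ frozen.

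By Step 2, $q_0$ is not generic. So $d\pr$ maps the real variations of its periods onto $T_yN_k$. A real hyperplane is not invariant under $i$. Hence one of these variations has an image $V$ with $d\phi(V)=0$ and $d\phi(iV)=1$.

Following Hubbard and Masur \cite{HM}, represent this variation by a closed real anti-invariant one-form $\nu$ on the double cover, vanishing near the zeros and the marked points of $q_0$. Identify the nearby surfaces by diffeomorphisms tending to the identity. For large $n$, the double covers of $q_n$ and $q_0$ then agree near the support of $\nu$.

For $\lambda$ in a small disc independent of $n$, the closed form $\sqrt{q_n}+\lambda\nu$ defines a differential $q_n^\lambda$ in the stratum of $q_n$. Its Beltrami coefficient is $\lambda\nu^{0,1}/(\sqrt{q_n}+\lambda\nu^{1,0})$, supported away from the zeros and poles. Thus $f_n(\lambda)=\pr(q_n^\lambda)$ is holomorphic, $f_n\to f_0$ uniformly, and $f_0'(0)=V$. Put $\epsilon_n=-\phi(\pr q_n)>0$. Then
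$$\phi(f_n(\lambda))=-\epsilon_n+\im\lambda+o(|\lambda|)\qquad(n\to\infty,\ \lambda\to0).$$

Since $q_n$ is frozen, \eqref{periods} gives $A_\zeta q_n^{i\lambda}=q_n^{\zeta\lambda}$ for small real $\lambda$. Choose $1<\kappa<1/\cos s_0$, and consider $q_n^{i\kappa\epsilon_n}$ with $s=s_0$. At its base point $\phi=(\kappa-1+o(1))\epsilon_n>0$. At both ends $\phi=(\kappa\cos s_0-1+o(1))\epsilon_n<0$. This contradicts the hypothesis on $U$.

So $\partial U$ is empty, and $U=\hT(W)$ by connectedness.
\end{proof}

\section{Motion of many thick pieces}\label{sec:many}

\subsection{Engines}
Let $Y$ be a piece with one node, of one of two types: a surface of genus two, or a sphere with three punctures. We call it a \emph{block}. In both cases every $X\in\T(Y)$ carries an integrable differential with a simple pole at the node. The following constants depend only on the type, and are chosen in this order.

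\begin{enumerate}
\item Fix $y^0\in\hT(Y)$ under a generic frozen differential. Choose $0<R<1/2$ so that the closed ball of radius $2R$ about $y^0$ lies in the neighbourhood given by Lemma~\ref{push}.

\item For $X$ in the projection of this ball, choose continuously an integrable differential $\psi_X=(1+O(z))\,dz^2/z$. Choose $s_0$ so small that, for all $s\le s_0$, all such $X$ and all $b\neq0$, applying $A_{\zeta_\pm}$ to $b\psi_X$ changes the pair $(X,-\frac1{2\pi i}\log b)$ by at most $R/16$. Here $b$ is followed as the coefficient of the pole. This is possible by compactness, since only the argument of $b$ matters.

\item Let $\eta$ be given by Lemma~\ref{push} for $s=s_0$ and some allowed $\delta$.

\item Choose an integer $r$, and put $m=2^r$, so that
\begin{equation}\label{constants}
(1-\eta)^r\le\tfrac12,\qquad (5/4)^r<\tfrac12R(m-1).
\end{equation}
\end{enumerate}

An \emph{engine} $E\subset S$ is a subsurface bounded by one curve $\alpha$ and made of $m$ blocks $Y_1,\dots,Y_m$ attached to a central sphere $C$. Thus $C$ has nodes $1,\dots,m$ and $\alpha$.

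By Lemma~\ref{immersion} and Fubini's theorem, we can choose $C^0\in\T(C)$ and $t_1,\dots,t_m\in\CC$ with the following property. For each $j$ there is a generic frozen differential over $(C^0,t_j)$ whose triple pole is at node $j$. It extends to a continuous family $q_{C,j}$ of such differentials over $(C,t_j)$, for $C$ in a ball $O_C$ about $C^0$. For $k\ne j$, including $k=\alpha$, write $e^{2\pi i\beta_{jk}(C)}$ for the coefficient of the simple pole of $q_{C,j}$ at node $k$.

For each $k\in\{1,\dots,m\}$, averaging over $[0,1]$ gives a real number $\theta_k$ such that $\theta_k+\re\beta_{jk}(C^0)$ is within $R/2$ of an integer for at least $R(m-1)$ indices $j\ne k$. Call these pairs $(j,k)$ \emph{good}. Shrink $O_C$ so that, for good pairs, the distance to an integer stays below $R$ on $O_C$.

Suppose $\sigma$ consists of the $m+1$ curves of the engine and possibly further curves outside $E$. The \emph{block coordinates} on $\N_\sigma$ are
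$$x_k=(Y_k,\tau_k-\theta_k)-y^0,\qquad \bx=(x_1,\dots,x_m).$$
Put $\|\bx\|=(\sum_k|x_k|^r)^{1/r}$, and let $\BB(\rho)$ be the closed ball of radius $\rho$ about $0$ for this norm. Write points of $\N_\sigma$ as $(\bx,y)$, where $y$ collects all other coordinates.

Call $y$ \emph{admissible} if $C\in O_C$ and, for every $j$, there are frozen differentials on the pieces outside $E$ which, together with $q_{C,j}$, satisfy the conditions for a tower at all nodes outside $E$ and at $\alpha$.

\begin{proposition}\label{engine}
Let $\H\subset\N_\sigma$ be open and saturated, and let $y$ be admissible. If $\H$ contains $\BB(R/2)\times\{y\}$, then it contains $\BB(R)\times\{y\}$.
\end{proposition}

\begin{proof}
Let $\|\bx\|=\rho\in[R/2,R]$. We construct a tower over $(\bx,y)$ whose ends have the same coordinate $y$ and have block coordinates of norm less than $\rho$. This suffices. If $\H$ contains the open ball of radius $\rho$ times $\{y\}$, it then contains the closed ball by saturation, and a larger ball by openness.

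Take $s=s_0$ and fix an index $j$. Use $Y_j$ as root, with the multiple of $\psi_{Y_j}$ required by \eqref{match}. Use $q_{C,j}$ on $C$ and frozen differentials outside $E$. Then $y$ does not move, and $x_j$ moves by at most $R/16$.

On a block $Y_k$ with $k\neq j$, we may use any differential over $(Y_k,\tau_k+\beta_{jk}(C))$. Since $q_{C,j}$ is frozen, the displacement of $x_k$ equals the displacement of this point of $\hT(Y)$. If $(j,k)$ is not good, use a frozen differential, so that $x_k$ does not move. If $(j,k)$ is good, the point lies within $2R$ of $y^0$, up to an integer and an imaginary translation of $t$. Lemma~\ref{push} then gives a differential for which both ends satisfy $|x_k^\pm|\le(1-\eta)|x_k|$.

By \eqref{constants}, the ends of the tower satisfy $\|\bx^\pm\|^r\le\rho^r+\Delta_j$, where
$$\Delta_j=(|x_j|+R/16)^r-\frac12\sum_{k:\,(j,k)\text{ good}}|x_k|^r .$$
Now sum over $j$. Minkowski's inequality and $m^{1/r}=2$ give
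$$\sum_j\Delta_j\le(\rho+R/8)^r-\tfrac12R(m-1)\rho^r\le\big((5/4)^r-\tfrac12R(m-1)\big)\rho^r<0 .$$
So $\Delta_j<0$ for some $j$.
\end{proof}

\subsection{One engine}
Let $\sigma_E$ consist of the $m+1$ curves of $E$, and let $Z$ be the piece outside $E$. Points of $\N_{\sigma_E}$ have the form $(\bx,C,y)$ with $y=(Z,\tau_\alpha)\in\T(Z)\times\CC$. By Lemma~\ref{exist}, $(C,y)$ is admissible whenever $C\in O_C$.

\begin{proposition}\label{drive}
Let $\H\subset\N_{\sigma_E}$ be open, saturated and invariant under imaginary translations of $\tau_\alpha$. Let $C\in O_C$. If $\H$ contains $\BB(R/2)\times\{(C,y)\}$ for one $y$, then it contains $\BB(R)\times\{(C,y)\}$ for every $y$.
\end{proposition}

\begin{proof}
Let $U$ be the open set of those $y$ for which $\BB(R/2)\times\{(C,y)\}\subset\H$. By Proposition~\ref{engine}, $\BB(R)\times\{C\}\times U\subset\H$. Regard $U$ as a subset of $\hT(Z)$ by setting $t=\tau_\alpha+\beta_{1\alpha}(C)$.

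Suppose $q\in\Q(Z)$ has both ends in $U$, for some $s\le s_0$. For each $\bx\in\BB(R/2)$, complete $q$ to a tower with root $Y_1$. Use a multiple of $\psi_{Y_1}$ on the root, $q_{C,1}$ on $C$, and frozen differentials on the other blocks. The ends lie in $\BB(R)\times\{C\}\times U$, so $\pr(q)\in U$. Theorem~\ref{leaf} now applies.
\end{proof}

\subsection{Two engines}\label{sec:two}
From now on assume that $g\ge4m+1$, with $m$ the constant for blocks of genus two, or that $n\ge6m+1$, with $m$ the constant for punctured blocks. One of these holds as soon as $g+n$ is large.

Then $S$ contains two disjoint engines $E,E'$ of the corresponding type, with boundaries $\alpha,\alpha'$. Between them lies a piece $M$ having a handle or a puncture. Put $\sigma=\sigma_E\cup\sigma_{E'}$. Points of $\N_\sigma$ have the form $(\bx,\bx',y)$, where
$$y=(C,\tau_\alpha,M,\tau_{\alpha'},C').$$

We claim that there is an open ball $\Y$ of values of $y$, with $C,C'\in O_C$, having the following property. For each of the $2m$ blocks taken as root, the differential $q_{C,j}$ or $q_{C',j}$ extends to generic frozen differentials on all three of $C,M,C'$, satisfying \eqref{match} and depending continuously on $y$.

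To see this, take a root in $E$. By \eqref{match}, the differential on $M$ must lie over a point of $\hT(M)$ that is an open function of $y$. By Lemma~\ref{immersion}, we can shrink the range of $y$ so that a continuous generic frozen choice exists. Do the same for $C'$, and then repeat for the other roots. This proves the claim.

Lemma~\ref{exist} supplies frozen differentials on the remaining blocks. So if $y\in\Y$, the admissibility condition holds for each engine, whatever the block coordinates of the other.

Choose open balls $O\Subset O^+\Subset\Y$, and put
$$B=\operatorname{int}\BB(2R/3)^2\times O,\qquad B^+=\operatorname{int}\BB(R)^2\times O^+ .$$

\begin{theorem}\label{expand}
There is $h_0$ such that any convex set which contains $\Pi(B+ih)$ for one $h\ge h_0$ contains $\Pi(B^++ih)$ for all $h\ge h_0$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{limit} to $K_h=\hull\Pi(B+ih)$. The resulting set $\H$ contains $B$. Let
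$$U=\{y\in\Y:\ \BB(R/2)^2\times\{y\}\subset\H\}.$$
This set is open and contains $O$. Applying Proposition~\ref{engine} to each engine in turn gives $\BB(R)^2\times U\subset\H$.

We show that $U=\Y$. If not, some open ball contained in $U$, with centre $c$ and radius at most $1$, has a boundary point $y\in\Y\setminus U$. Take the block $Y_1$ of $E$ as root. Consider the holomorphic map
$$\Psi:(q_C,q_M,q_{C'})\longmapsto(t,C,\tau_\alpha,M,\tau_{\alpha'},C')$$
in period coordinates, near the generic frozen triple over $y$. Here $\pr(q_C)=(C,t)$, and $\tau_\alpha,\tau_{\alpha'}$ are defined by \eqref{match}. Its differential is block triangular, with the differentials of the three maps $\pr$ on the diagonal. By Lemma~\ref{immersion} it satisfies the hypothesis of Lemma~\ref{push}.

Apply that lemma at $(t_1,y)$, with centre $(t_1,c)$ and $s=s_0$. We obtain a triple over $(t_1,y)$ whose ends have their $y$-coordinates in $U$. Given $(\bx,\bx')\in\BB(R/2)^2$, complete this triple to a tower, using a multiple of $\psi_{Y_1}$ on the root and frozen differentials on the other blocks. The coordinate $x_1$ moves by at most $R/16+O(\delta)$. The other block coordinates move by $O(\delta)$, uniformly in $(\bx,\bx')$. For small $\delta$ both ends therefore lie in $\BB(R)^2\times U$. Hence $y\in U$, a contradiction.

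Thus $\H$ contains the closure of $B^+$. By Proposition~\ref{limit} there is $h_0$ with
$$\Pi(B^++ih)\subset\hull\Pi(B+ih)\qquad\text{for all }h\ge h_0 .$$
Since $\overline B\subset B^+$, there is $\epsilon>0$ such that $B+ih'\subset B^++ih$ whenever $|h-h'|\le\epsilon$. Any two vectors $h,h'\ge h_0$ are joined by finitely many steps of this size within the same range. The theorem follows.
\end{proof}

\section{Convex hulls in $\T(S)$}\label{sec:hulls}

We keep the notation of Section~\ref{sec:two}. Write $h_0$ also for the vector all of whose entries equal $h_0$. Enlarging $h_0$ if necessary, the set
$$\Omega=\Pi(B+ih_0)$$
is open and relatively compact in $\T(S)$.

\begin{lemma}\label{translate}
Let $K$ be a convex set containing $\Omega$. If $f\in\Mod(S)$ is supported in the complement of $E$, or in the complement of $E'$, then $f(\Omega)\subset K$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $f$ is supported in $Z=S\setminus E$. By Theorem~\ref{expand}, $K$ contains $\Pi(B^++ih)$ for all $h\ge h_0$. Keep the entries of $h$ on $\sigma_{E'}$ equal to $h_0$, and let the remaining entries $h_E$ tend to infinity.

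Plumb the curves of $\sigma_{E'}$ first. This produces a point of $\T(Z)$, together with a coordinate at the node $\alpha$ inherited from $M$. Write $\Pi_E$ for the plumbing map of $\sigma_E$. By (P),
$$\Pi(b+ih)=\Pi_E\big(\omega(b)+ih_E+o(1)\big)\qquad(b\in B^+),$$
where $\omega:B^+\to\N_{\sigma_E}$ is a local biholomorphism. It preserves the coordinates $(\bx,C)$, and its remaining coordinates do not depend on $\bx$.

Let $\H\subset\N_{\sigma_E}$ be the set given by Proposition~\ref{limit} for the constant family $K$. It is invariant under imaginary translations of $\tau$. Brouwer's theorem, used as in the proof of that proposition, shows that $\omega(B^+)\subset\H$. By Proposition~\ref{drive},
$$\BB(R)\times\{C\}\times\big(\T(Z)\times\CC\big)\subset\H$$
for every $C$ that occurs in $O^+$.

The mapping class $f$ changes only the marking of $Z$ and the twisting about $\alpha$. So (P) also gives
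$$f\,\Pi(b+ih)=\Pi_E\big(\omega_f(b)+ih_E+o(1)\big),$$
where $\omega_f$ is continuous and again preserves $(\bx,C)$. Thus $\omega_f(\overline B)$ is a compact subset of $\H$. For large $h_E$ it follows that $\Pi(B+ih)\subset f^{-1}(K)$. Theorem~\ref{expand}, applied to the convex set $f^{-1}(K)$, gives $\Omega\subset f^{-1}(K)$.
\end{proof}

\begin{theorem}\label{main}
The hull of $\Omega$ is $\T(S)$. Consequently, so is the hull of some finite set.
\end{theorem}

\begin{proof}
The group $\Mod(S)$ is generated by the Lickorish twists, the half-twists exchanging consecutive punctures, and the pushes of one puncture around the standard loops through single handles; see \cite[Chapters 4 and 9]{FM}. Arrange the handles and the punctures in a row, with $E$ at one end, $E'$ at the other and $M$ between them. Take the puncture to be pushed, if there is one, in $M$. Since $M$ contains a handle in the first case of Section~\ref{sec:two} and a puncture in the second, each generator is supported in the complement of $E$ or of $E'$.

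Let $K=\hull(\Omega)$. Suppose $\gamma(\Omega)\subset K$, and let $f$ be a generator or its inverse. Lemma~\ref{translate} applied to $\gamma^{-1}(K)$ gives $\gamma f(\Omega)\subset K$. By induction, $K$ contains every translate of $\Omega$.

By ergodicity, almost every geodesic meets a translate of $\Omega$ at some positive time and at some negative time. Hence $K$ is dense.

Now let $X\in\T(S)$. Extend beyond $X$ all geodesic segments from points of $\Omega\setminus\{X\}$ to $X$. By Teichm\"uller's theorem, the points reached beyond $X$ form a nonempty open set. This set meets $K$, so $X$ lies between two points of $K$. Therefore $K=\T(S)$.

The last statement follows from Lemma~\ref{finite}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
Let $F$ be the finite set of Theorem~\ref{main}. Every large ball about a given point contains $F$. If $\varphi$ is convex, then $\{\varphi\le\max_F\varphi\}$ is a convex set containing $F$, so $\varphi$ is bounded above. A convex function on $\RR$ that is bounded above is constant. Thus $\varphi$ is constant on every complete geodesic, and hence on $\T(S)$.
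\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{finite}]
It suffices to treat a neighbourhood of one point $X$. A geodesic is the image of a diameter under a holomorphic map from the unit disc into a fixed bounded domain. By the Cauchy estimates, a geodesic segment between points at distance $O(\epsilon)$ from $X$, parametrized by $[0,1]$, is within $O(\epsilon^2)$ of the corresponding straight segment.

Let $d=\dim_\RR\T(S)$, and let $v_0,\dots,v_d$ be the vertices of a regular Euclidean simplex of diameter $\epsilon$ centred at $X$. For $(t_1,\dots,t_d)\in[0,1]^d$, put $y_0=v_0$, and let $y_k$ be the point with parameter $t_k$ on the geodesic from $y_{k-1}$ to $v_k$. Then $y_d$ is a continuous map from the cube to $\hull\{v_0,\dots,v_d\}$.

This map is within $O(\epsilon^2)$ of the map built from straight segments. The latter sends the open cube homeomorphically onto the open simplex, and sends boundary to boundary. For small $\epsilon$, a degree argument shows that the image of $y_d$ contains a neighbourhood of $X$.
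\end{proof}

\begin{proof}[Proof of Lemma~\ref{exist}]
Call a differential $q$ on $X$ \emph{level} if there is a continuous function $H\ge0$ on $X\setminus\{p\}$ with two properties. It vanishes at the zeros of $q$ and at the marked points other than $p$. Each local branch of $\im\sqrt q$ has a primitive whose absolute value is $H$.

These primitives define an anti-invariant harmonic function $\hat H$ on the double cover. So an element of $\Q(W)$ is level exactly when it is frozen. In that case $H$ vanishes somewhere on every small circle about $p$, because the circle lifts to a connected curve.

\smallskip
\noindent\emph{Claim.} Let $q_n$ be level differentials, on converging surfaces, which converge away from $p$ to a differential $q\ne0$ having at most a triple pole at $p$. Suppose that, for each small circle about $p$ and all large $n$, the function $H_n$ vanishes somewhere on that circle. Then $q$ is level and has a triple pole.
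\smallskip

The function $H_n$ is $1$-Lipschitz for the flat metric of $q_n$. Hence a subsequence converges locally uniformly away from $p$. The limit $H$ shows that $q$ is level, and it vanishes somewhere on every small circle about $p$.

If $q$ had at most a simple pole at $p$, then $\hat H$ would extend to a harmonic function on a compact surface, forcing $q=0$. If $q$ had a double pole, exactness of $\im\sqrt q$ would give $H=c\log(1/|w|)+O(1)$ with $c>0$. This contradicts the vanishing on small circles, and the claim is proved.

Now suppose that $q_n$ are frozen and $\pr(q_n)$ converges. If the $q_n$ were unbounded in the vector bundle of differentials with the allowed poles, dividing by their norms would give a nonzero limit without a triple pole. The claim excludes this. So a subsequence converges, and by the claim its limit is frozen.

For existence, fix $(X,t)$ and put $a=e^{2\pi it}$. Add a marked point $p_\epsilon$ at $w=\epsilon a$, where $\epsilon>0$. Strebel's theorem \cite[\S23]{St} gives a differential $q_\epsilon$ with a double pole at $p$ and at most simple poles at the other marked points, whose closed horizontal trajectories about $p$ fill the complement of a connected graph. This graph contains the zeros and the other marked points.

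The flat distance to the graph shows that $q_\epsilon$ is level. The graph contains $p_\epsilon$ and does not lie in a small disc about $p$. It therefore meets each small circle about $p$ once $\epsilon$ is small. Near $p$,
$$q_\epsilon=\frac{c_\epsilon(w)}{w^2(w-\epsilon a)}\,dw^2$$
with $c_\epsilon$ holomorphic. Since the trajectories about $p$ are closed, $c_\epsilon(0)$ is a positive multiple of $a$.

The differentials with these allowed poles form a vector bundle that extends over $\epsilon=0$. Rescale the $q_\epsilon$ by positive constants and pass to a nonzero limit as $\epsilon\to0$. By the claim, the limit is frozen, and its leading coefficient is a positive multiple of $a$. One more positive rescaling gives a frozen differential over $(X,t)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG} E. Arbarello, M. Cornalba and P. Griffiths, \emph{Geometry of algebraic curves, Volume II}, Springer, 2011.

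\bibitem{BCGGM} M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky and M. M\"oller, \emph{Strata of $k$-differentials}, Algebr. Geom. 6 (2019).

\bibitem{BS} T. Bridgeland and I. Smith, \emph{Quadratic differentials as stability conditions}, Publ. Math. IH\'ES 121 (2015).

\bibitem{Toy} Y. Chen, R. Chernov, M. Flores, M. Fortier Bourque, S. Lee and B. Yang, \emph{Toy Teichm\"uller spaces of real dimension 2: the pentagon and the punctured triangle}, Geom. Dedicata 197 (2018).

\bibitem{CRS} Y.-E. Choi, K. Rafi and C. Series, \emph{Lines of minima and Teichm\"uller geodesics}, Geom. Funct. Anal. 18 (2008); arXiv:math/0605135.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FR} M. Fortier Bourque and K. Rafi, \emph{Non-convex balls in the Teichm\"uller metric}, J. Differential Geom. 110 (2018).

\bibitem{GW} S. Gupta and M. Wolf, \emph{Quadratic differentials, half-plane structures, and harmonic maps to trees}, Comment. Math. Helv. 91 (2016).

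\bibitem{HK} J. Hubbard and S. Koch, \emph{An analytic construction of the Deligne--Mumford compactification of the moduli space of curves}, J. Differential Geom. 98 (2014).

\bibitem{HM} J. Hubbard and H. Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).

\bibitem{LR} A. Lenzhen and K. Rafi, \emph{Length of a curve is quasi-convex along a Teichm\"uller geodesic}, J. Differential Geom. 88 (2011).

\bibitem{M75} H. Masur, \emph{On a class of geodesics in Teichm\"uller space}, Ann. of Math. 102 (1975).

\bibitem{M82} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).

\bibitem{M09} H. Masur, \emph{Geometry of Teichm\"uller space with the Teichm\"uller metric}, Surveys in Differential Geometry XIV, International Press, 2009.

\bibitem{Mi} Y. Minsky, \emph{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. 83 (1996).

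\bibitem{R} K. Rafi, \emph{Thick-thin decomposition for quadratic differentials}, Math. Res. Lett. 14 (2007).

\bibitem{St} K. Strebel, \emph{Quadratic differentials}, Springer, 1984.

\bibitem{V} W. Veech, \emph{The Teichm\"uller geodesic flow}, Ann. of Math. 124 (1986).

\end{thebibliography}
\end{document}
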